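\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\pom}{\partial\Omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}

\title[Flatness and Poisson kernels]{The critical rate of flatness for the existence of Poisson kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

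\begin{document}

\begin{abstract}
We find the critical rate of flatness at which harmonic measure in $\R^n$, $n\ge3$, stops behaving as it does in the plane. If the Reifenberg numbers of a domain satisfy $\int_0^1\Theta(x,r)^4\,dr/r<\infty$, then harmonic measure lives on a set of $\sigma$-finite area, and it has a Poisson kernel whenever the boundary has finite area. Both statements fail for every exponent larger than $4$. Neither Ahlfors regularity nor quantitative connectivity is assumed. We also extend Makarov's law of the iterated logarithm, and deduce that the harmonic measure of a $\delta$-Reifenberg flat domain has dimension $n-1+O(\delta^3)$, which is sharp.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In the free boundary problems of Kenig and Toro \cite{KT99,KT03,KT06}, the geometry of a domain $\Omega\subset\R^n$ is read off from its Poisson kernel $d\omega/d\sigma$. Here $\omega$ is harmonic measure and $\sigma=\Hn|_{\pom}$. For instance, Bortz, Engelstein, Goering, Toro and Zhao \cite{BEGTZ} proved that two complementary domains with a common Ahlfors regular boundary are vanishing chord-arc domains exactly when both Poisson kernels exist and have logarithm in $VMO_{\rm loc}$. This paper concerns the question that underlies such results. Once Ahlfors regularity is dropped, how does $\omega$ compare with $\Hn$, and when is there a Poisson kernel at all?

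For Jordan domains in the plane the answer is known. If the boundary has finite length then the Poisson kernel exists, by the theorem of F. and M. Riesz \cite{RR}. In general $\omega$ has dimension one, and its density obeys Makarov's law of the iterated logarithm \cite{Mak}. It lives on a set of $\sigma$-finite length \cite{Pom,Wol93}. At $\omega$-almost every point the ratio $\omega(B(x,r))/r$ either has a positive finite limit or oscillates between $0$ and $\infty$. The last piece of this picture was conjectured by Bishop \cite{Bis} and proved by Choi \cite{Choi}.

For $n\ge3$ the Poisson kernel exists in chord-arc domains \cite{DJ,Sem}. Badger \cite{Bad} showed that in an NTA domain of finite area $\sigma\ll\omega$, and that $\omega\ll\sigma$ on the set where $\sigma$ has finite lower density. Beyond this the planar theory breaks down, even for very flat domains. Wolff \cite{Wol95} built snowflakes whose harmonic measure has dimension larger, or smaller, than $n-1$ (see also \cite{LVV,LNV}). From these, Azzam, Mourgoglou and Tolsa \cite{AMT} obtained a Reifenberg flat domain of finite area with no Poisson kernel.

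We locate the point at which the breakdown occurs. For $x\in\pom$ and $0<r<1$, let $\Theta(x,r)$ be the least $\delta\in[0,1]$ for which there is a unit vector $\nu$ with
\begin{equation}\label{e:flat}
\{X\in B(x,r):(X-x)\cdot\nu>\delta r\}\subset\Omega\cap B(x,r)\subset\{X:(X-x)\cdot\nu\ge-\delta r\}.
\end{equation}
This combines the flatness number and the separation property used in \cite{BEGTZ}. A bounded domain is \emph{$\delta$-Reifenberg flat} if $\Theta\le\delta$ on $\pom\times(0,r_*]$ for some $r_*>0$. We write
\[
k(x,r)=\frac{\omega(B(x,r))}{r^{n-1}}.
\]

\begin{theorem}\label{t:main}
Let $n\ge3$, let $\Omega\subset\R^n$ be any domain, and let $E$ be the set of $x\in\pom$ such that
\begin{equation}\label{e:quartic}
\int_0^1\Theta(x,r)^4\,\frac{dr}{r}<\infty.
\end{equation}
Then, up to a set of harmonic measure zero, $E=E_r\cup E_s$, where:
\begin{itemize}
\item[\rm(i)] $E_r$ is $(n-1)$-rectifiable, $\omega$ and $\Hn$ are mutually absolutely continuous on $E_r$, and $k(x,r)$ has a positive finite limit as $r\to0$ for $x\in E_r$.
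\item[\rm(ii)] $\Hn(E_s)=0$, and for $x\in E_s$
\[
\liminf_{r\to0}k(x,r)=0,\qquad\limsup_{r\to0}k(x,r)=\infty.
\]
\end{itemize}
If $\sigma$ is locally finite, then $\omega(E_s)=0$.
\end{theorem}

\begin{corollary}\label{c:riesz}
If \eqref{e:quartic} holds $\omega$-almost everywhere, then $\omega$ lives on a set of $\sigma$-finite $\Hn$ measure. If in addition $\Hn(\pom)<\infty$, then $\omega\ll\sigma$.
\end{corollary}

Without \eqref{e:quartic}, Makarov's law survives with one extra term, which is cubic in the flatness.

\begin{theorem}\label{t:lil}
There are $\eps_0,C>0$, depending only on $n$, with the following property. Let $\beta:(0,1]\to(0,\eps_0]$ be nondecreasing, with $r^{-1/4}\beta(r)$ nonincreasing. Put $A_q(r)=\int_r^1\beta(s)^q\,ds/s$ and suppose that $A_2(0)=\infty$. Let $\Omega\subset\R^n$ be any domain. Then for $\omega$-almost every $x$ such that $\Theta(x,r)\le\beta(r)$ for all small $r$,
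\begin{equation}\label{e:lil}
|\log k(x,r)|\le C A_3(r)+C\sqrt{A_2(r)\log\log A_2(r)}\qquad\text{for all small }r.
\end{equation}
In particular, the harmonic measure of a $\delta$-Reifenberg flat domain, $\delta\le\eps_0$, has upper and lower pointwise dimension within $C\delta^3$ of $n-1$ almost everywhere.
\end{theorem}

Neither the exponent $4$ nor the exponent $3$ can be improved.

\begin{theorem}\label{t:sharp}
Let $n\ge3$.
\begin{itemize}
\item[\rm(i)] For every $a\in(0,1/4)$ there are bounded domains $\Omega_1,\Omega_2\subset\R^n$, both satisfying $\Theta(x,r)\le C(\log(e/r))^{-a}$ at all boundary points, such that the following holds. The harmonic measure of $\Omega_1$ vanishes on every set of $\sigma$-finite $\Hn$ measure. The boundary of $\Omega_2$ has finite area, and it contains a compact set of zero area and positive harmonic measure.
\item[\rm(ii)] There is $c=c(n)>0$ such that, for every small $\delta>0$, some $\delta$-Reifenberg flat domain has harmonic measure of dimension at least $n-1+c\delta^3$, and another has harmonic measure of dimension at most $n-1-c\delta^3$.
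\end{itemize}
\end{theorem}

\begin{remark}
Given $q>4$, take $a\in(1/q,1/4)$. Then $\int_0^1\sup_x\Theta(x,r)^q\,dr/r<\infty$ for $\Omega_1$ and $\Omega_2$, so both parts of Corollary \ref{c:riesz} fail with $q$ in place of $4$. In terms of the modulus $(\log(e/r))^{-a}$, the planar theorems hold for $a>1/4$ and fail for $a<1/4$. We make no claim about $a=1/4$.
\end{remark}

To our knowledge, the only rate of flatness previously known to imply Corollary \ref{c:riesz} is square summability. That condition produces bi-Lipschitz parametrizations \cite{Tor,DT}, so it leads back to the Ahlfors regular case. Condition \eqref{e:quartic} allows purely unrectifiable boundaries. Regarding dimension, the doubling estimates of \cite{KT97} give $n-1+o(1)$ as $\delta\to0$, and the size of the boundary gives the upper bound $n-1+C\delta^2$ \cite{MV}. For boundaries that are not flat, see \cite{Bou}, the recent papers \cite{CT,LT} and the survey \cite{Tol}.

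As in \cite{Car,JW,Wol95}, we study $f=\log|\nabla u|$, where $u$ is the Green function. In the plane $f$ is harmonic. In higher dimensions $-\Delta f$ is the scalar curvature of the level sets of $u$, which is quadratic in $\Theta$ and has no sign. Wolff's construction rests on the observation that, for a single small perturbation of a half-space, the resulting change of entropy vanishes to second order but not to third \cite{Wol95,LVV}. The idea of Theorem \ref{t:sharp}(ii) is therefore his. Our contribution is a pointwise form of this cancellation which holds when all scales interact. We construct a vector field $Y$, tangent to the level sets, such that
\begin{equation}\label{e:idea}
\Delta f+Y\cdot\nabla f=-\div Y+\cE,\qquad |Y|\lesssim\frac{\Theta^2}{\dist(\cdot,\pom)},\quad|\cE|\lesssim\frac{\Theta^4}{\dist(\cdot,\pom)^2},
\end{equation}
where $\Theta$ has to be enlarged by a harmless tail. The term $\div Y$ disappears when it is integrated against $u$. What remains is a drift, and \eqref{e:quartic} says that this drift is square summable over scales.

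Section \ref{s:prelim} collects definitions and estimates for the Green function. Section \ref{s:equation} establishes \eqref{e:idea}. Section \ref{s:density} contains the proofs of Theorems \ref{t:main} and \ref{t:lil}, and Section \ref{s:sharp} that of Theorem \ref{t:sharp}. A standard improvement of flatness argument is deferred to Appendix \ref{a:green}. Appendix \ref{a:area} contains an approximation of domains adapted from \cite{AMT}.

\section{Preliminaries}\label{s:prelim}

Unless we say otherwise, the constants $c,C$, and those implicit in $\approx$ and $O(\cdot)$, depend only on $n$. We fix a domain $\Omega$ and a pole $X_0\in\Omega$, and let $\omega$ and $u$ be the corresponding harmonic measure and Green function. Recall that $u$ extends to a nonnegative subharmonic function on $\R^n\setminus\{X_0\}$ which vanishes outside $\overline\Omega$ and satisfies $\Delta u=\omega$ (see \cite{AG}).

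The function $\Theta$ is lower semicontinuous. We put $\Theta(x,r)=1$ for $r\ge1$. If $x,x'\in\pom$ and $B(x',r')\subset B(x,r)$, then
\begin{equation}\label{e:mono}
\Theta(x',r')\le2(r/r')\,\Theta(x,r).
\end{equation}
In particular \eqref{e:quartic} implies that $\Theta(x,r)\to0$ as $r\to0$.

\begin{definition}[Flatness with a tail]
For $x\in\pom$ and $r>0$, set
\[
b(x,r)=\sup_{s\ge r}\,(r/s)^{1/4}\,\Theta(x,s).
\]
\end{definition}

For $r\le1$ and $s\ge r$ we have
\begin{equation}\label{e:b}
b(x,r)\ge r^{1/4},\qquad b(x,s)\le(s/r)^{1/4}b(x,r).
\end{equation}
By \eqref{e:mono}, $b(x',r')\approx b(x,r)$ whenever $|x-x'|\le Cr$ and $r'\approx r$. Also by \eqref{e:mono}, $b(x,r)^4\le C\int_r^\infty(r/s)\,\Theta(x,s)^4\,ds/s$. Hence
\begin{equation}\label{e:b4}
\int_0^1b(x,r)^4\,\frac{dr}r\le C+C\int_0^1\Theta(x,r)^4\,\frac{dr}r .
\end{equation}

\begin{definition}[Flat sets]
A nonempty compact set $F\subset\pom$ is \emph{flat} if $\Theta\le\eps_0$ on $F\times(0,r_*]$ for some $r_*>0$.
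\end{definition}

Here $\eps_0=\eps_0(n)$ is a small constant, which will be decreased finitely many times. Constants denoted by $C_F$ may depend on $\Omega$, $X_0$ and $F$. The next lemma is proved in Appendix \ref{a:green}.

\begin{lemma}\label{l:green}
Let $F$ be flat. There is $r_0>0$ such that for $x\in F$ and $0<r\le100r_0$ we have $b(x,r)\le\eps_0$, and there is a vector $p=p(x,r)\neq0$ with
\begin{equation}\label{e:green}
\sup_{X\in B(x,r)}\big|u(X)-\big(p\cdot(X-x)\big)^+\big|\le C\,b(x,r)\,r\,|p|.
\end{equation}
Moreover \eqref{e:flat} holds with $\nu=\nu(x,r):=p/|p|$ and $\delta=Cb(x,r)$.
\end{lemma}

We always take $100r_0<\min\{1,\dist(X_0,\pom)\}$. Let $x,x'\in F$, $r\le4r_0$, $|x-x'|\le10r$ and $r/10\le r'\le10r$. Comparing both vectors with $p(x,20r)$ by means of Lemma \ref{l:green}, we get
\begin{equation}\label{e:pp}
|p(x',r')-p(x,r)|\le C\,b(x,r)\,|p(x,r)|.
\end{equation}
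Testing $\Delta u=\omega$ against bump functions and using \eqref{e:green}, we also get
\begin{equation}\label{e:kp}
k(x,r)\approx|p(x,r)|,\qquad\omega(B(x,5r))\le C\,\omega(B(x,r))\qquad(x\in F,\ r\le r_0).
\end{equation}

\begin{definition}[Sawtooth region]
Let $F$ be flat and $r_1=r_0^2$. Write $d(X)=\dist(X,\pom)$ and $D(X)=\dist(X,F)$, and set
\[
\cS=\{X\in\Omega: D(X)<10\,d(X),\ D(X)<r_1\}.
\]
For $X\in\cS$ let $\hat X\in F$ be a nearest point, chosen measurably, and put $b(X)=b(\hat X,D(X))$. On $\cS$ we define
\[
f=\log|\nabla u|,\qquad N=\frac{\nabla u}{|\nabla u|},\qquad\rho=\frac u{|\nabla u|}.
\]
\end{definition}

The following lemma shows in particular that $\nabla u\ne0$ in $\cS$.

\begin{lemma}\label{l:saw}
At every $X\in\cS$,
\begin{equation}\label{e:int}
|\nabla u|\approx k(\hat X,D),\qquad\rho=(1+O(b))\,d,\qquad|\nabla f|+|\nabla N|\le C\,b/D.
\end{equation}
If $x\in F$, $r\le r_0$ and $X\in\cS\cap B(x,3r)$, then
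\begin{equation}\label{e:chain}
|N(X)-\nu(x,r)|+\big|f(X)-\log|p(x,r)|\big|\le C\min\Big\{b(X)\Big(\frac rD\Big)^{1/4},\ \eps_0\log\frac{6r}D\Big\}.
\end{equation}
Finally, for such $x$ and $r$,
\begin{align}
\int_{\cS\cap B(x,r)}(r/D)^{1/2}\,|\nabla u|\,dX&\le C\,r\,\omega(B(x,r)),\label{e:pack1}\\
\int_{\cS}\frac{b^4}{D^2}\,u\,dX&\le C\sup_{z\in F}\int_0^1b(z,s)^4\,\frac{ds}s.\label{e:pack2}
\end{align}
\end{lemma}

\begin{proof}
Let $p=p(\hat X,4D)$. Lemma \ref{l:green} gives $d(X)=(X-\hat X)\cdot p/|p|+O(bD)$. In $B(X,D/20)$ the function $u-p\cdot(\,\cdot-\hat X)$ is harmonic and $O(bD|p|)$. Thus $|\nabla u-p|+D|\nabla^2u|\le Cb|p|$ at $X$, and \eqref{e:int} follows.

Summing \eqref{e:pp} over dyadic scales bounds the left side of \eqref{e:chain} by $C\int_D^{6r}b(\hat X,s)\,ds/s$. Then \eqref{e:b} and $b\le\eps_0$ give \eqref{e:chain}.

By \eqref{e:int} and Fubini's theorem, for $g\ge0$,
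\[
\int_\cS g\,\frac{|\nabla u|}D\,dX\le C\int_{\pom}\int_{\cS_y}g\,D^{-n}\,dX\,d\omega(y),\qquad\cS_y=\{X\in\cS:|X-y|<2D(X)\}.
\]
The set $\cS_y\cap\{s<D\le2s\}$ has volume at most $Cs^n$. If $g=(rD)^{1/2}1_{B(x,r)}$, the inner integral is at most $Cr$, and it vanishes unless $y\in B(x,3r)$. This proves \eqref{e:pack1}. For \eqref{e:pack2} take $g=b^4$ and let $z\in F$ be nearest to $y$. For $X\in\cS_y$ we have $|\hat X-z|\le6D(X)$, so $b(X)\approx b(z,D(X))$. Since $u\approx D|\nabla u|$, \eqref{e:pack2} follows.
\end{proof}

\section{An Equation for the Gradient from Control on Flatness}\label{s:equation}

Throughout this section $F$ is a flat set and we work in $\cS$. The scalar curvature of the level sets of $u$ is
\[
\cK=(\div N)^2-\sum_{i,l}\partial_iN^l\,\partial_lN^i .
\]
We begin with a classical identity.

\begin{lemma}\label{l:scal}
We have $\nabla f=\partial_NN-(\div N)N$ and $\Delta f=-\cK$.
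\end{lemma}

\begin{proof}
Since $\nabla u=e^fN$ is divergence free, $\partial_Nf=-\div N$. By the symmetry of the Hessian,
\[
\nabla f=e^{-f}(\nabla^2u)N=e^{-f}\partial_N(e^fN)=(\partial_Nf)N+\partial_NN.
\]
This is the first formula. When we take its divergence the second derivatives of $N$ cancel, and we obtain the second.
\end{proof}

The quantity $\cK$ is a sum of $2\times2$ Jacobians, so it is a divergence. Writing curvature as the divergence of a connection form is a familiar device (see \cite{MS}), as is treating Jacobians one scale at a time (see \cite{CLMS}). The difficulty here is that $N$ may turn without bound as we approach $F$, while we need a potential that is quadratic in $b$ at every point.

\begin{theorem}\label{t:Y}
There are a smooth vector field $Y$ and a smooth function $\cE$ on $\cS$ such that
\begin{equation}\label{e:Y}
\div Y+Y\cdot\nabla f=\cK+\cE,\qquad Y\cdot N=0,\qquad|Y|\le C\frac{b^2}D,\qquad|\cE|\le C\frac{b^4}{D^2}.
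\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: truncations of $N$.} Let $s_j=2^{-j}r_0$ for $j\ge0$, and let $F_j$ be a maximal $s_j$-separated subset of $F$. For $x\in F_j$ choose $0\le\phi_{j,x}\in C_c^\infty(B(x,3s_j))$ with $|\nabla\phi_{j,x}|\le C/s_j$, in such a way that $\sum_x\phi_{j,x}\le1$, with equality on $\{D\le s_j\}$. Put
\[
N_j=N+\sum_{x\in F_j}\phi_{j,x}\,\big(\nu(x,s_j)-N\big).
\]
Then $N_j=N$ near every point where $D\ge3s_j$.

Consider a point where $D<3s_j$, and write $b_j=b\,(s_j/D)^{1/4}$. By \eqref{e:chain}, $|\nu(x,s_j)-N|\le Cb_j$ for the boundedly many $x$ that contribute. We have
\[
dN_j=\Big(1-\sum_x\phi_{j,x}\Big)\,dN+\sum_x\big(\nu(x,s_j)-N\big)\,d\phi_{j,x},
\]
and the first term vanishes unless $D>s_j$. Moreover $N\cdot dN=0$, and $N\cdot(\nu-N)=-\frac12|\nu-N|^2$ for every unit vector $\nu$. Therefore
\begin{equation}\label{e:Nj}
|N_j-N|+s_j|dN_j|\le Cb_j,\qquad|N\cdot(N_j-N)|+s_j|N\cdot dN_j|\le Cb_j^2 .
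\end{equation}
The same bounds hold for $N_{j+1}$ at this point.

\emph{Step 2: a primitive.} For $1\le i,l\le n$ define one-forms on $\cS$ by the locally finite sums
\[
\alpha^{il}=\sum_{j\ge0}\Big[(N_{j+1}^i-N_j^i)\,dN_{j+1}^l-(N_{j+1}^l-N_j^l)\,dN_j^i\Big].
\]
The exterior derivative of the $j$th term is $dN_{j+1}^i\wedge dN_{j+1}^l-dN_j^i\wedge dN_j^l$. Hence
\begin{equation}\label{e:dalpha}
d\alpha^{il}=dN^i\wedge dN^l-dN_0^i\wedge dN_0^l .
\end{equation}
On $\cS$ we have $N_0=\sum_x\phi_{0,x}\,\nu(x,r_0)$, $D<r_0^2$ and $b^4\ge D$. So the last term of \eqref{e:dalpha} is at most $Cr_0^{-2}\le Cb^4/D^2$. By \eqref{e:Nj}, summing over those $j$ with $3s_j>D$,
\begin{equation}\label{e:alpha}
\begin{gathered}
|\alpha^{il}|\le C\sum_j\frac{b_j^2}{s_j}\le C\frac{b^2}D,\\
\Big|\sum_iN^i\alpha^{il}\Big|+\Big|\sum_lN^l\alpha^{il}\Big|\le C\sum_j\frac{b_j^3}{s_j}\le C\frac{b^3}D .
\end{gathered}
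\end{equation}

\emph{Step 3: the field $Y$.} Let $U_i=e_i-N^iN$ be the tangential part of the $i$th coordinate vector. For a vector field $Z$ write $\div_fZ=\div Z+Z\cdot\nabla f$. We use three identities:
\begin{equation}\label{e:three}
\begin{gathered}
\sum_{i,l}(dN^i\wedge dN^l)(U_i,U_l)=\cK,\qquad\div_fU_i=-N^i\div N,\\
[U_i,U_l]=N^i\,\partial_{U_l}N-N^l\,\partial_{U_i}N .
\end{gathered}
\end{equation}
The first follows from $N\cdot dN=0$. For the second, $\div U_i=-\partial_NN^i-N^i\div N$, while $U_i\cdot\nabla f=\partial_NN^i$ by Lemma \ref{l:scal}. The third holds because $\partial_{U_i}N^l=e^{-f}\,\nabla^2u(U_i,U_l)$ is symmetric in $i$ and $l$.

Define
\[
Y=\sum_{i,l}\big[\alpha^{il}(U_l)\,U_i-\alpha^{il}(U_i)\,U_l\big].
\]
Then $Y\cdot N=0$ and $|Y|\le Cb^2/D$. From $d\alpha(U,U')=\partial_U(\alpha(U'))-\partial_{U'}(\alpha(U))-\alpha([U,U'])$ we get
\[
\div_fY=\sum_{i,l}\Big[d\alpha^{il}(U_i,U_l)+\alpha^{il}([U_i,U_l])+\alpha^{il}(U_l)\div_fU_i-\alpha^{il}(U_i)\div_fU_l\Big].
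\]
By \eqref{e:dalpha} and \eqref{e:three}, the first terms add up to $\cK+O(b^4/D^2)$. By \eqref{e:three}, in each of the other terms one upper index of $\alpha^{il}$ is contracted with $N$, and the result is multiplied by a derivative of $N$. So \eqref{e:alpha} and \eqref{e:int} show that they add up to $O(b^4/D^2)$.
\end{proof}

We will use Theorem \ref{t:Y} in the following form.

\begin{corollary}\label{c:V}
Let $\Psi$ be smooth on an interval containing $f(\cS)$, and put
\[
V=\Psi(f)\,\nabla u-u\,\Psi'(f)\,(\nabla f+Y).
\]
Then $\div V=-u\cL$, where
\begin{equation}\label{e:L}
\cL=\Psi''(f)\,\big(|\nabla f|^2+Y\cdot\nabla f\big)+\Psi'(f)\,\big(\cE-Y\cdot\nabla f\big).
\end{equation}
\end{corollary}

\begin{proof}
Differentiate, using $\Delta u=0$, $Y\cdot\nabla u=0$ and $\Delta f+\div Y=\cE-Y\cdot\nabla f$.
\end{proof}

\section{An Application to the Density of Harmonic Measure}\label{s:density}

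\subsection{A Maximal Inequality}

Let $F$ be flat. In this subsection $\Psi$ is as in Corollary \ref{c:V}, with $\Psi>0$ and $|\Psi'|\le\Psi$. By \eqref{e:int} and \eqref{e:Y},
\begin{equation}\label{e:VN}
V=\Psi(f)\,|\nabla u|\,\big(N+O(\eps_0)\big).
\end{equation}
For $t>0$ define, on $\cS$,
\[
\eta_t=\min\Big\{1,\Big(\frac{4\rho}{D+t}-1\Big)^+\Big\},\qquad T_t=\{0<\eta_t<1\}.
\]
The function $\eta_t$ is locally Lipschitz and vanishes unless $D+t<5d$. On $T_t$ we have $1/4<\rho/(D+t)<1/2$ and
\[
\nabla\eta_t=\frac4{D+t}\Big(\nabla\rho-\frac\rho{D+t}\nabla D\Big),\qquad\nabla\rho=N-\rho\nabla f=N+O(\eps_0).
\]
Since $|\nabla D|\le1$, it follows that $N\cdot\nabla\eta_t\approx|\nabla\eta_t|\approx1/D$ almost everywhere on $T_t$. Thus the flux of $V$ has a sign:
\begin{equation}\label{e:sign}
V\cdot\nabla\eta_t\approx1_{T_t}\,\Psi(f)\,|\nabla u|/D .
\end{equation}

Fix a Lipschitz function $\chi$ with values in $[0,1]$, equal to $1$ on $\{D\le r_1/2\}$ and to $0$ on $\{D\ge3r_1/4\}$. Put
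\[
I(t)=\int_\cS\chi\,V\cdot\nabla\eta_t,\qquad K(t)=\int_\cS\chi\,\eta_t\,u\,|\cL| .
\]
The function $\chi\eta_t$ has compact support in $\cS$, and $\eta_t\nabla\chi$ is supported in a compact subset of $\cS$ that does not depend on $t$. So Corollary \ref{c:V} gives
\begin{equation}\label{e:I}
0\le I(t)\le C_{F,\Psi}+\int_\cS\chi\,\eta_t\,u\,\cL ,
\end{equation}
where $C_{F,\Psi}$ depends on $\Psi$ only through the maximum of $\Psi(f)$ on that compact set.

For $x\in F$ and $r\le r_1/2$ let $X_{x,r}=x+\frac34r\,\nu(x,r)\in\cS$. By \eqref{e:kp} and \eqref{e:chain},
\begin{equation}\label{e:fk}
f(X_{x,r})=\log k(x,r)+O(1).
\end{equation}

\begin{lemma}\label{l:max}
For all $M,t>0$, the set of $x\in F$ such that $\Psi(f(X_{x,r}))>M$ for some $r\in[4t,r_1/2]$ has outer $\omega$-measure at most $C\,(I(t)+K(t))/M$.
\end{lemma}

\begin{proof}
Fix $x\in F$ and $r\in[4t,r_1/2]$. Write $B=B(x,r)$, $\nu=\nu(x,r)$ and $\Psi_0=\Psi(f(X_{x,r}))$. Since $\log\Psi$ is $1$-Lipschitz, \eqref{e:chain} and \eqref{e:VN} give
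\[
V=\Psi_0\,|\nabla u|\,\Big(\nu+O\big(\eps_0(r/D)^{1/2}\big)\Big)\qquad\text{in }\cS\cap B .
\]
Let $\varphi(X)=\min\{1,(2-2|X-x|/r)^+\}$. By \eqref{e:flat}, $-\nu\cdot\nabla\varphi\ge-C\eps_0/r$ in $\Omega$. In the ball $B(X_{x,r},r/100)$ we have $-\nu\cdot\nabla\varphi\ge1/r$, $\eta_t=1$ and $|\nabla u|\approx k(x,r)$. Using \eqref{e:pack1} for the errors, we obtain
\[
-\int_\cS\eta_t\,V\cdot\nabla\varphi\ge(c-C\eps_0)\,\Psi_0\,\omega(B).
\]
By Corollary \ref{c:V}, the left side equals $\int_\cS\varphi\,(V\cdot\nabla\eta_t-\eta_tu\cL)$. Hence, for $\eps_0$ small,
\[
\Psi_0\,\omega(B)\le C\int_{\cS\cap B}\big(V\cdot\nabla\eta_t+\eta_t\,u\,|\cL|\big).
\]
Since $\chi=1$ on $B$, the lemma follows from the Vitali covering lemma and \eqref{e:kp}.
\end{proof}

\subsection{The Quartic Condition}

\begin{proof}[Proof of Theorem \ref{t:main}]
We claim that, for $\omega$-almost every $x\in E$ and for either sign, if $\pm\log k(x,r)$ is bounded below as $r\to0$, then it is also bounded above.

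Suppose not. By countable additivity, inner regularity and \eqref{e:b4}, the set where the claim fails for some fixed sign contains a flat set $F$ with $\omega(F)>0$ such that
\[
\sup_{x\in F}\int_0^1b(x,r)^4\,\frac{dr}r<\infty,\qquad\inf_{x\in F,\ r\le r_0}\pm\log k(x,r)>-\infty.
\]
By \eqref{e:int} there is a constant $M_0$ such that $Z:=M_0\pm f\ge3$ on $\cS$. We take $\Psi(f)=\log Z$, so that $\Psi'(f)=\pm1/Z$ and $\Psi''(f)=-1/Z^2$. By \eqref{e:L} and \eqref{e:Y},
\[
\cL\le-\frac{|\nabla f|^2}{Z^2}+2\,|Y|\,\frac{|\nabla f|}Z+|\cE|\le|Y|^2+|\cE|\le C\frac{b^4}{D^2}.
\]
Thus $u\cL^+$ is integrable on $\cS$, by \eqref{e:pack2}. Since $\cL=2\cL^+-|\cL|$, \eqref{e:I} yields
\[
I(t)+K(t)\le C_{F,\Psi}+2\int_\cS u\,\cL^+\qquad\text{for all }t>0 .
\]
Letting $t\to0$ and then $M\to\infty$ in Lemma \ref{l:max}, we find that $\sup_rZ(X_{x,r})<\infty$ for $\omega$-almost every $x\in F$. In view of \eqref{e:fk}, this contradicts the choice of $F$ and proves the claim.

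Let $E_s$ be the set of $x\in E$ where $\liminf k=0$ and $\limsup k=\infty$. Let $E_r$ be the set of $x\in E$ where $0<\liminf k\le\limsup k<\infty$. By the claim, these sets cover $\omega$-almost all of $E$. The density theorem \cite[Theorem 6.9]{Mat} shows that $\Hn(E_s)=0$, that $E_r$ has $\sigma$-finite $\Hn$ measure, and that $\omega$ and $\Hn$ are mutually absolutely continuous on $E_r$.

By \cite[Theorem 1.1]{AHM}, if the harmonic measure of an arbitrary domain is absolutely continuous with respect to $\Hn$ on a set of finite $\Hn$ measure, then its restriction to that set is rectifiable. So $E_r$ is rectifiable, and $\lim k(x,r)$ exists at almost every point of $E_r$. Removing a null set gives (i).

Finally, suppose that $\sigma$ is locally finite. If $\Theta(x,r)\le1/4$, the projection of $\pom\cap B(x,r)$ along $\nu$ contains a disc of radius $r/2$, so $\sigma(B(x,r))\ge cr^{n-1}$. Hence
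\[
\limsup_{r\to0}\frac{\sigma(B(x,r))}{\omega(B(x,r))}=\infty\qquad\text{for }x\in E_s.
\]
By the differentiation theorem for Radon measures, $\omega(E_s)=0$.
\end{proof}

Corollary \ref{c:riesz} is an immediate consequence.

\subsection{The Law of the Iterated Logarithm}

\begin{proof}[Proof of Theorem \ref{t:lil}]
It suffices to prove \eqref{e:lil} almost everywhere on a compact set $F$ on which $\Theta(x,r)\le\beta(r)$ for $r\le r_*$. Since $A_2(0)=\infty$, the monotone function $r^{-1/4}\beta(r)$ tends to infinity as $r\to0$. So, after decreasing $r_0$, we have $b\le\beta(D)$ on $\cS$.

Take $\Psi(f)=e^{sf}$ with $|s|\le1$, and let $\kappa=s^2\beta^2+|s|\beta^3$. By \eqref{e:L},
\[
u\,|\cL|\le C\,\kappa(D)\,\Psi(f)\,|\nabla u|/D .
\]
The function $\kappa(r)$ is nondecreasing and $\kappa(r)/r$ is nonincreasing. Hence $\kappa(D)\,\tau/(D+\tau)\le\kappa(\tau)$ for $0<\tau\le1$. Also $\eta_1=0$ and $0\le-\partial_\tau\eta_\tau\le2\cdot1_{T_\tau}/(D+\tau)$. It follows that
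\[
\kappa(D)\,\eta_t\le2\int_t^1\kappa(\tau)\,1_{T_\tau}\,\frac{d\tau}\tau .
\]
Together with \eqref{e:sign} and \eqref{e:I}, this gives
\[
K(t)\le C\int_t^1\kappa(\tau)\,I(\tau)\,\frac{d\tau}\tau,\qquad I(t)\le C_F+K(t),
\]
with $C_F$ independent of $s$. By Gronwall's inequality,
\begin{equation}\label{e:gron}
I(t)+K(t)\le C_F\exp\big(Cs^2A_2(t)+C|s|A_3(t)\big).
\end{equation}

For large $m$ define $t_m$ by $A_2(t_m)=2^m$. Apply Lemma \ref{l:max} with $t=t_m/4$, with $s=\pm(2^{-m}\log m)^{1/2}$, and with $M$ equal to $m^2$ times the exponential in \eqref{e:gron}. By the Borel--Cantelli lemma and \eqref{e:fk}, for $\omega$-almost every $x\in F$ and all large $m$,
\[
|\log k(x,r)|\le C\sqrt{2^m\log m}+CA_3(t_m)\qquad\text{for }t_m\le r\le t_{m-1}.
\]
For such $r$ we have $A_2(r)\ge2^{m-1}$. Since $\beta$ is nondecreasing,
\[
A_3(t_m)-A_3(r)\le\beta(r)\big(A_2(t_m)-A_2(r)\big)\le\beta(r)A_2(r)\le A_3(r).
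\]
This proves \eqref{e:lil}. The statement on dimension is the case $\beta\equiv\delta$.
\end{proof}

\section{Sharpness of the Exponents}\label{s:sharp}

The examples are snowflakes in the spirit of \cite{Wol95}. Since the drift $Y\cdot\nabla f$ is already cubic, we need to expand the Green function only to first order.

\begin{proposition}\label{p:snow}
Let $0\le a<1/4$ and $\varsigma\in\{1,-1\}$, and let $\delta_0>0$ be small, depending on $n$. There is a bounded domain $\Omega\subset\R^n$ such that
\[
\Theta(x,r)\le C\delta_0(\log(e/r))^{-a}\qquad\text{for all }x\in\pom,\ 0<r<1,
\]
and, for $\omega$-almost every $x$,
\[
\varsigma\log k(x,r)\ge c\,\delta_0^3\,(\log(1/r))^{1-3a}\qquad\text{for all small }r.
\]
\end{proposition}

\subsection{The Construction}

We will choose, in this order and depending only on $n$, large constants $R$, $R'$, $L$ and a small constant $\lambda$. Then we take $\delta_0$ small. Until these are fixed, $C$ and $O(\cdot)$ do not depend on them, while the constant in $O_*(\cdot)$ may depend on $R,R',L,\lambda$. Put
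\[
\ell_j=\lambda^j,\qquad\delta_j=\delta_0(1+j)^{-a}.
\]
Since $n\ge3$, there are unit vectors $\xi_1,\xi_2,\xi_3\in e_n^\perp$ with sum zero. Let
\[
\gamma(y)=c_1+c_2+c_3,\qquad c_i=\cos(\xi_i\cdot y).
\]
For a symmetric matrix $H$ write $Q(H)=(\operatorname{tr}H)^2-\operatorname{tr}(H^2)$. As $\xi_i\cdot\xi_l=-1/2$ for $i\ne l$, we have $Q(\nabla^2\gamma)=\frac32(c_1c_2+c_2c_3+c_1c_3)$. The mean value of $c_1c_2c_3$ is $1/4$, and that of $c_i^2c_l$ is $0$. Hence
\begin{equation}\label{e:mean}
\text{the mean value of }\gamma\,Q(\nabla^2\gamma)\text{ is }9/8 .
\end{equation}

Let $\Omega_0$ be a ball of radius $1/\delta_0$. Given the smooth domain $\Omega_{j-1}$, let $\nu_z$ be its inner unit normal at $z$, and let $\{z_i\}$ be a maximal $L\ell_j$-separated subset of $\pom_{j-1}$. Let $W_i\subset\R^n$ be the Voronoi cell of $z_i$. Let $\chi_i$ be the indicator function of $W_i\cap B(z_i,2L\ell_j)$, convolved with a standard mollifier supported in $B(0,\ell_j)$. Choose rotations $O_i$ with $O_i\nu_{z_i}=e_n$, and set
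\[
\Phi_j(X)=X+\varsigma\,\delta_j\ell_j\sum_i\chi_i(X)\,\gamma\big(O_i(X-z_i)/\ell_j\big)\,\nu_{z_i},\qquad\Omega_j=\Phi_j(\Omega_{j-1}).
\]
Since the cells do not overlap,
\[
|\Phi_j-\mathrm{id}|\le3\delta_j\ell_j,\qquad|\nabla\Phi_j-\mathrm{Id}|+\ell_j|\nabla^2\Phi_j|\le C\delta_j .
\]
So $\Phi_j$ is a diffeomorphism of $\R^n$. By induction, in each ball $B(z,2\ell_j)$ with $z\in\pom_j$, the domain $\Omega_j$ is the region above a graph over the tangent plane, with second derivatives at most $C'\delta_j/\ell_j$. Indeed, the bound at step $j-1$ gives the bound $(4\lambda C'+C)\delta_j/\ell_j$ at step $j$, so a dimensional constant $C'$ will do.

The maps $\Phi_j\circ\dots\circ\Phi_1$ converge uniformly, and the steps after the $j$th move points by at most $6\delta_{j+1}\ell_{j+1}$ in total. Each step at worst halves distances, so the images of two distinct points are $\ell_j$-separated for some $j$. The limit $\Phi$ is therefore injective. It is the identity outside a compact set, so it is a homeomorphism of $\R^n$. We put $\Omega=\Phi(\Omega_0)$.

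The domains $\Omega$ and $\Omega_j$ agree outside the $6\delta_{j+1}\ell_{j+1}$-neighborhood of $\pom_j$. Hence
\begin{equation}\label{e:theta}
\Theta(x,r)\le C\delta_j\Big(\frac r{\ell_j}+\frac{\ell_{j+1}}r\Big)\qquad(x\in\pom,\ \ell_{j+1}\le r<\ell_j).
\end{equation}
This gives the first assertion of Proposition \ref{p:snow}. It also shows that $F=\pom$ is flat. We use Sections \ref{s:prelim}--\ref{s:density} with this $F$, so that $D=d$. From \eqref{e:theta}, $\delta_{j-1}\le2\delta_j$ and $\lambda^{1/4}\le1/2$ we get, for all large $j$,
\begin{equation}\label{e:bj}
b(x,h\ell_j)\le C\delta_j\min\{h,1/h\}^{1/4}\qquad\text{for }\sqrt\lambda/8\le h\le8/\sqrt\lambda .
\end{equation}

\subsection{The Mean Drift}

Fix a large $j$, and write $\ell=\ell_j$, $\delta=\delta_j$ and $\Sigma=\pom_{j-1}$. Integrals over $\Sigma$ are taken with respect to $\Hn$. For $z\in\Sigma$ define $q(z)=|\nabla u(z+\ell\nu_z)|$ and
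\[
G(z)=\ell^2\int_{1/R}^R(Y\cdot\nabla f)(z+h\ell\nu_z)\,h\,dh,\qquad\overline G(z)=\fint_{\Sigma\cap B(z,R\ell)}G .
\]
By \eqref{e:int}, \eqref{e:Y} and \eqref{e:bj}, $|G|\le C\delta^3$. We call $z$ \emph{good} if $B(z,R'\ell)$ lies in a single cell $W_i$.

\begin{lemma}\label{l:drift}
There is $C=C(n)$ with the following property. Given $R$, suppose that $R'$ is large enough, that $L\ge R'$, and that $\lambda L$ and $\delta_0$ are small enough. Then, for all large $j$ and all good $z$,
\[
\big|\overline G(z)+\varsigma\delta^3/8\big|\le C\delta^3/R .
\]
\end{lemma}

\begin{proof}
Consider any sequence of such configurations along which $R'\to\infty$, $\lambda L\to0$ and $\delta\to0$. It suffices to show that $\overline G(z)/\delta^3$ tends to $-\varsigma/8+O(1/R)$ along a subsequence.

Use coordinates $y=(y',h)$ in which $z=0$, $\nu_z=e_n$ and $\ell=1$, and divide $u$ by $q(z)$. On compact sets, $\Sigma$ lies within $O(\lambda\delta)$ of $\{h=0\}$. Only one $\chi_i$ is nonzero there, it equals $1$, and $\nu_{z_i}=e_n+O(\lambda L\delta)$. The later steps of the construction move points by $O(\lambda\delta)$. So, along a subsequence, the points $x=(x',x_n)\in\pom$ satisfy
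\[
x_n=\varsigma\delta\,\tilde\gamma(x')+o(\delta),
\]
uniformly on compact sets. Here $\tilde\gamma$ is $\gamma$ composed with an isometry of $\R^{n-1}$.

The bound \eqref{e:bj} is summable over dyadic $h$. So \eqref{e:pp} and the normalization give $p(x,2h)=e_n+O(\delta)$ for $x\in\pom$ with $|x|\le1/\sqrt\lambda$ and for $\sqrt\lambda\le h\le1/\sqrt\lambda$. By \eqref{e:green}, $u(x+he_n)=h+O(\delta h)$. Thus the harmonic functions $(u-y_n)/\delta$ are locally bounded in the upper half-space. A subsequence converges, locally with all derivatives, to a harmonic function $v$ with
\[
|v(y',h)+\varsigma\tilde\gamma(y')|\le Ch\qquad\text{for all }h>0.
\]
The function $v+\varsigma e^{-h}\tilde\gamma$ is harmonic and $O(h)$. By reflection and Liouville's theorem it is a multiple of $h$. Writing $\nabla'$ for the gradient in $y'$, we conclude that, locally uniformly,
\[
\delta^{-1}\nabla f\to\nabla\partial_hv=\varsigma\nabla(e^{-h}\tilde\gamma),\qquad\delta^{-2}\cK\to Q(\nabla'^2v)=e^{-2h}Q(\nabla'^2\tilde\gamma).
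\]

By \eqref{e:Y}, a subsequence of $\delta^{-2}Y$ converges locally weak-$*$ in $L^\infty$ to a field $\overline Y$ with
\[
|\overline Y|\le C/h,\qquad\overline Y\cdot e_n=0,\qquad\div\overline Y=e^{-2h}Q(\nabla'^2\tilde\gamma).
\]
Since $\overline Y$ is horizontal, the last equation holds on almost every horizontal plane. Let $B_R'$ be the ball of radius $R$ in $\R^{n-1}$. Integrating by parts on these planes, we obtain
\begin{align*}
\lim\frac{\overline G(z)}{\delta^3}&=\varsigma\int_{1/R}^Rhe^{-h}\fint_{B'_R}\overline Y\cdot\nabla'\tilde\gamma\,dy'\,dh\\
&=-\varsigma\int_{1/R}^Rhe^{-3h}\,dh\ \fint_{B'_R}\tilde\gamma\,Q(\nabla'^2\tilde\gamma)\,dy'+O(1/R).
\end{align*}
By \eqref{e:mean}, this equals $-\varsigma\cdot\frac19\cdot\frac98+O(1/R)$.
\end{proof}

\subsection{The Counterexamples}

\begin{proof}[Proof of Proposition \ref{p:snow}]
Take $\Psi(f)=e^{sf}$ with $|s|\le1$. For large $j$ put
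\[
t_j=\ell_j\sqrt\lambda,\qquad J_j=\int_\cS V\cdot\nabla\eta_{t_j},\qquad w_j=\eta_{t_j}-\eta_{t_{j-1}},\qquad\cM_j=\int_\Sigma q^{1+s}.
\]
Then $0\le w_j\le1$. The function $w_j$ is supported in the layer $\{t_j/4\le d\le2t_{j-1}\}$, and it equals $1$ on $\{2t_j\le d\le t_{j-1}/4\}$.

In this layer we use the normal coordinates $X=z+h\ell\nu_z$, $z\in\Sigma$. By \eqref{e:int} and \eqref{e:bj}, the following hold up to factors $1+O_*(\delta)$:
\begin{equation}\label{e:coord}
dX=\ell\,dh\,d\Hn(z),\qquad d=h\ell,\qquad|\nabla u|=q(z),\qquad u=h\ell\,q(z).
\end{equation}
Likewise $q(z')=(1+O_*(\delta))\,q(z)$ when $|z-z'|\le10L\ell$. Together with \eqref{e:sign} and \eqref{e:bj}, these relations give
\begin{equation}\label{e:JM}
J_{j-1}\approx\cM_j\approx J_j,\qquad\int w_j\,u\,e^{sf}\,\frac{b^i}{d^2}\le C\delta^i\cM_j\quad(i=2,3,4).
\end{equation}
Covering $\pom$ by balls of radius $\ell_j$ with bounded overlap, and using \eqref{e:int}, we also get
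\begin{equation}\label{e:ks}
\int k(x,\ell_j)^s\,d\omega(x)\le C\cM_j .
\end{equation}

Next we estimate $P_j=\int w_j\,u\,e^{sf}\,Y\cdot\nabla f$. By \eqref{e:bj} and \eqref{e:coord}, the region $h\notin[1/R,R]$ contributes $O(R^{-3/4}\delta^3\cM_j)$. The rest contributes $\int_\Sigma q^{1+s}G+O_*(\delta^4\cM_j)$. By Fubini's theorem we may replace $G$ by $\overline G$, at the cost of another error $O_*(\delta^4\cM_j)$.

In a surface ball of $\Sigma$ of radius $L\ell$, the points that are not good lie within $R'\ell$ of boundedly many bisecting hyperplanes, each almost orthogonal to $\Sigma$. They therefore carry at most a fraction $CR'/L$ of $\cM_j$. Lemma \ref{l:drift} now gives
\[
\varsigma P_j=\Big(-\frac18+O\big(R^{-3/4}+R'/L\big)+O_*(\delta)\Big)\,\delta^3\cM_j .
\]
We fix $R$, $R'$, $L$, $\lambda$ and an upper bound for $\delta_0$, in this order, so that $\varsigma P_j\le-\delta^3\cM_j/10$.

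Let $s$ have the sign of $-\varsigma$. By Corollary \ref{c:V} and \eqref{e:JM}, for all $j$ beyond some $j_0$ that does not depend on $s$,
\[
J_j-J_{j-1}=\int w_j\,u\,\cL\le\Big(-\frac{|s|\,\delta_j^3}{10}+Cs^2\delta_j^2+C|s|\,\delta_j^4\Big)\cM_j .
\]
Given $m>j_0$, choose $|s|=c'\delta_m$, with $c'$ small. Then $J_j\le(1-c''|s|\delta_m^3)\,J_{j-1}$ for $j_0<j\le m$. So, by \eqref{e:JM} and \eqref{e:ks},
\[
\int k(x,\ell_m)^s\,d\omega(x)\le C_F\exp\big(-c''|s|\,m\,\delta_m^3\big).
\]
Chebyshev's inequality gives
\[
\omega\Big(\Big\{x:\varsigma\log k(x,\ell_m)\le\tfrac12c''m\,\delta_m^3\Big\}\Big)\le C_F\exp\big(-\tfrac12c'c''m\,\delta_m^4\big).
\]
The right side is summable in $m$ because $a<1/4$. The Borel--Cantelli lemma proves the proposition for the radii $r=\ell_m$, and \eqref{e:kp} takes care of the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Part (ii) is Proposition \ref{p:snow} with $a=0$ and $\varsigma=\mp1$. For $\Omega_1$ take $\varsigma=-1$. Then $k(x,r)\to0$ almost everywhere, so $\omega$ vanishes on sets of finite $\Hn$ measure by \cite[Theorem 6.9]{Mat}.

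For $\Omega_2$, start from the domain $\Omega$ given by $\varsigma=1$. There is a compact set $F\subset\pom$ with $\omega(F)>0$ such that $k(x,r)\ge c_F(\log(1/r))^2$ for $x\in F$ and $r\le1/2$. Consequently
\begin{equation}\label{e:count}
F\text{ is covered by }C_F\,2^{m(n-1)}m^{-2}\text{ balls of radius }2^{-m},\qquad m=1,2,\dots
\end{equation}
In particular $\Hn(F)=0$. Let $\Omega_2\supset\Omega$ be the domain provided by Lemma \ref{l:area}. By the maximum principle, the harmonic measure of $F$ in $\Omega_2$ is at least $\omega(F)>0$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l:green}}\label{a:green}

We may assume that $r_*<\min\{1,\dist(X_0,\pom)/2\}$. Fix $x\in F$ and translate so that $x=0$. For $r\le r_*$ put
\[
M(r)=\sup_{B_r}u,\qquad\mathbf e(r)=\inf_{p\ne0}\ \frac{\sup_{B_r}|u-(p\cdot X)^+|}{r|p|}.
\]
Let $\tau\in(0,1/8)$ be a constant to be fixed in Step 3, and assume that $\eps_0\le\tau$.

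\emph{Step 1: comparison with a half-ball.} Scale so that $r=1$, and write $M=M(1)$. Let \eqref{e:flat} hold with $\nu=e_n$ and $0<\delta\le\eps_0$. The function $u$ is subharmonic and vanishes on $B_1\cap\{x_n<-\delta\}$. Comparing it with the harmonic measure of the spherical part of $\partial(B_1\cap\{x_n>-2\delta\})$, we get
\[
u\le CM\delta\quad\text{on }B_{3/4}\cap\{x_n\le2\delta\}.
\]

Let $B^+_s=B(2\delta e_n,s)\cap\{x_n>2\delta\}$. Let $w$ be the bounded harmonic function in $B_{1/2}^+$ that equals $u$ on the spherical part of the boundary and $0$ on the flat part. Then $0\le u-w\le CM\delta$. Put $\mu=\partial_nw(2\delta e_n)\in(0,CM]$, and for $\vartheta\ge0$ put
\[
W_\vartheta=\sup_{B^+_{1/4}}|w-\vartheta\,(x_n-2\delta)|.
\]
Odd reflection and interior estimates give
\begin{equation}\label{e:A1}
|\mu-\vartheta|\le CW_\vartheta,\qquad\sup_{B_\tau}|u-\mu x_n^+|\le CM\delta+C\tau^2W_\vartheta .
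\end{equation}
Since $w$ is positive, the boundary Harnack inequality in a half-ball also gives $W_0\le C\mu$.

\emph{Step 2: a first scale.} The normals in \eqref{e:flat} at the scales $r$ and $r/2$ differ by $O(\eps_0)$. So the points $r\nu/2$, for $r=2^{-j}r_*$, form a Harnack chain. Hence $M(r)\ge c_Fr^m$ for some $m=m(n)$, while $M(r_*)\le C_F$. It follows that, for some $j$ bounded independently of $x\in F$, the radius $r=\tau^jr_*$ satisfies $M(\tau r)\ge\tau^{m+1}M(r)$.

Assume that $\eps_0\le\tau^{m+3}$, and scale this radius to $1$. Then $M\delta\le\tau^2M(\tau)$. For small $\tau$, \eqref{e:A1} with $\vartheta=0$ gives first $M(\tau)\le2\mu\tau$, and then $\mathbf e(\tau)\le C\tau$.

\emph{Step 3: iteration.} In the setting of Step 1, suppose that $|u-(p\cdot X)^+|\le\eps|p|$ on $B_1$, where $\eps$ is at most a small constant $\eps_1(n)$. Since $u=0$ on $B_1\cap\{x_n<-\delta\}$,
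\begin{equation}\label{e:A2}
\big|\,p/|p|-e_n\big|\le C(\eps+\delta).
\end{equation}
Thus $M\le2|p|$ and $W_{|p|}\le C(\eps+\delta)|p|$. Applying \eqref{e:A1} and scaling back, we find that
\[
\mathbf e(r)<\eps_1\quad\Longrightarrow\quad\mathbf e(\tau r)\le C\tau\,\mathbf e(r)+C\tau^{-1}\Theta(x,r).
\]

Fix $\tau$ so that $C\tau<\min\{\tau^{1/2},\eps_1\}$, and then take $\eps_0$ small. The implication can now be iterated from the scale found in Step 2. Since $\Theta(x,s)\le(s/r)^{1/4}b(x,r)$ for $s\ge r$, summing a geometric series gives
\[
\mathbf e(r)\le C_F\,r^{1/2}+C\,b(x,r)
\]
for all small $r$, uniformly in $x\in F$. Also $r^{1/4}\le b(x,r)\le\max\{\eps_0,(r/r_*)^{1/4}\}$. So \eqref{e:green} and the bound $b\le\eps_0$ hold once $r_0$ is small. The last assertion of the lemma follows from \eqref{e:A2}. \qed

\section{Approximation by a flat domain of finite area}\label{a:area}

Enlarging a snowflake away from a small set of positive harmonic measure is the idea of \cite{AMT}. We need a version that preserves the modulus of flatness.

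\begin{lemma}\label{l:area}
Let $\beta(r)=\delta_0(\log(e/r))^{-a}$, with $0<a<1/4$ and $\delta_0$ small. Let $\Omega$ be a bounded domain with $\Theta(x,r)\le C\beta(r)$ for all $x\in\pom$ and $r<1$, and let $F\subset\pom$ be a nonempty compact set satisfying \eqref{e:count}. Then there is a bounded domain $\tilde\Omega\supset\Omega$ with $F\subset\partial\tilde\Omega$ and $\Hn(\partial\tilde\Omega)<\infty$, whose flatness numbers are at most $C'\beta(r)$ for all small $r$.
\end{lemma}

\begin{proof}
Let $g$ be the signed distance to $\pom$, positive in $\Omega$. On any ball of radius $r\le1/10$ that meets $\pom$, it is within $C\beta(r)r$ of an affine function with gradient of length one.

Put $\ell(X)=\min\{\dist(X,F),1\}$. Take a Whitney decomposition $\{Q\}$ of $\R^n\setminus F$ whose side lengths $\ell_Q$ are comparable to a small dimensional multiple of $\ell$. Let $\{\phi_Q\}$ be an associated smooth partition of unity, with $\phi_Q$ supported in $2Q$. If $4Q$ meets $\pom$, choose an affine function $g_Q$ with
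\[
|\nabla g_Q|=1,\qquad0\le g_Q-g\le C\beta(\ell_Q)\ell_Q\quad\text{on }4Q.
\]
Otherwise let $g_Q=g$. Define $\tilde g=\sum_Q\phi_Qg_Q$ off $F$, and $\tilde g=0$ on $F$. Then
\begin{equation}\label{e:B1}
0\le\tilde g-g\le C\beta(\ell)\,\ell .
\end{equation}
So $\tilde\Omega=\{\tilde g>0\}$ is a bounded open set, $\Omega\subset\tilde\Omega$ and $F\subset\partial\tilde\Omega$.

Let $y\in\partial\tilde\Omega\setminus F$ and $\ell=\ell(y)$. By \eqref{e:B1}, $y$ is within $C\delta_0\ell$ of $\pom$. Hence only affine functions $g_Q$ contribute to $\tilde g$ on $B(y,c\ell)$, and any two of them differ by $O(\beta(\ell)\ell)$ there. It follows that, on this ball,
\[
|\nabla\tilde g|\ge1/2,\qquad|\nabla^2\tilde g|\le C\beta(\ell)/\ell .
\]
Thus $\partial\tilde\Omega\cap B(y,c\ell)$ is a graph of area at most $C\ell^{n-1}$. By \eqref{e:count}, the part of $\partial\tilde\Omega$ where $2^{-m-1}<\ell\le2^{-m}$ has area at most $C_Fm^{-2}$. Since $\Hn(F)=0$, we get $\Hn(\partial\tilde\Omega)<\infty$.

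Next we check flatness at $y\in\partial\tilde\Omega$. At a scale $r\le c\ell(y)$, the bounds above give flatness at most $C\beta(\ell)r/\ell\le C\beta(r)$. If $c\ell(y)\le r\le c$, then by \eqref{e:B1} the function $\tilde g$ is within $C\beta(r)r$ on $B(y,r)$ of an affine function with gradient of length one. This gives the same bound.

Finally, by \eqref{e:flat}, a point of $\tilde\Omega$ at distance $s<c$ from $\partial\tilde\Omega$ is joined by a segment in $\tilde\Omega$ to a point at distance at least $2s$. Iterating, we reach a point at distance at least $c$ from $\partial\tilde\Omega$. Such a point lies in $\Omega$, by \eqref{e:B1} and the flatness of $\Omega$. Hence $\tilde\Omega$ is connected.
\end{proof}

\end{document}
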